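\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\title{Ordinary and non-ordinary curves of large genus over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{teor}{Theorem}[section]
\newtheorem{cor}[teor]{Corollary}
\newtheorem{lem}[teor]{Lemma}
\newtheorem{prop}[teor]{Proposition}

\def\op{\operatorname}
\def\mm{{\mathcal M}}
\def\mb{\overline{\mathcal M}}
\def\cc{{\mathcal C}}
\def\dd{{\mathcal D}}
\def\kk{{\mathcal K}}
\def\oo{{\mathcal O}}
\def\pp{{\mathcal P}}
\def\qq{{\mathcal Q}}
\def\ww{{\mathcal W}}
\def\fq{\mathbb F_q}
\def\ql{\mathbb Q_\ell}
\def\dep{\op{dp}}
\def\rg{R\Gamma}
\def\spec{\op{Spec}}
\def\e{\medskip}
\def\nt{\noindent}

\begin{document}
\maketitle

\begin{abstract}
Let $p$ be any prime. We compute the $\ell$-adic cohomology of the ordinary locus, and of the other strata by the $a$-number, of the moduli space $\mm_g$ in characteristic $p$, in a range of degrees that tends to infinity with $g$. For the ordinary locus we find the polynomial ring on the even $\kappa$ classes. We deduce that the $a$-numbers of the curves of genus $g$ over $\fq$ follow the distribution of Cais, Ellenberg and Zureick-Brown to any prescribed order in $1/q$, as soon as $g$ exceeds an explicit bound independent of $p$.
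\end{abstract}

\section*{Introduction}
Curves of small genus over a finite field can be counted by writing down their equations. In this way E. Nart and C. Ritzenthaler \cite{nr} found the number of points of each stratum of $\mm_3$ by the Newton polygon in characteristic two; for instance, $q^6-q^4+1$ of the $q^6+q^5+1$ points are ordinary. In large genus no such equations are available. The leading terms of $|\mm_g(\fq)|$ are nevertheless known, because the theorems of J. Harer \cite{ha} and of I. Madsen and M. Weiss \cite{mw} can be specialized to characteristic $p$ \cite{ae}. The strata have no counterpart over $\mathbb C$, and much less is known about them. C. Faber and G. van der Geer \cite{fg} found the dimension of the strata by the $p$-rank, and R. Pries \cite{pr} that of the locus of $p$-rank $g-2$ and $a$-number two; see \cite{pr2} for a survey.

What proportion of the curves of large genus is ordinary? Recall that the $a$-number of a smooth curve is the dimension of its space of exact regular differentials, and that it vanishes precisely for ordinary curves. B. Cais, J. Ellenberg and D. Zureick-Brown \cite{cez} showed that a random principally quasi-polarized $p$-divisible group over $\fq$ has $a$-number $r$ with limiting probability
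\begin{equation}\label{cez}
q^{-r(r+1)/2}\prod_{i=1}^{\infty}(1+q^{-i})^{-1}\prod_{i=1}^r(1-q^{-i})^{-1},
\end{equation}
and they asked whether Jacobians behave in the same way. Their experiments with hyperelliptic and plane curves show both agreements and discrepancies, and the family of all curves is out of reach of experiment.

In this paper we show that the family of all curves obeys (\ref{cez}) to every order in $1/q$. Let $\mm_g^{(r)}$ be the stratum of $a$-number $r$. We prove that
$$
H^*(\mm_g^{(r)},\ql)=\ql[\kappa_2,\kappa_4,\kappa_6,\dots;\,c_1,\dots,c_r]
$$
in all degrees $i$ with $g\ge48(r+i+5)^8$, where the $c_j$ are the Chern classes of the bundle of exact differentials. In degree zero, together with normality, this gives the irreducibility of the stratum. It follows that for $g\ge 48(r+2N+4)^8$ the proportion of curves with $a$-number $r$ is (\ref{cez}) up to a factor $1+O(q^{-N})$. The implied constant depends on $g$ and $p$. Thus no other power series in $1/q$ can describe these proportions, but we do not obtain the limit $g\to\infty$ for fixed $q$. Nor do we treat the individual non-ordinary Newton polygons.

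In Section \ref{sec:1} we prove a Lefschetz theorem: the low degree cohomology of any perverse sheaf on $\mb_{g,n}$ is carried by the curves having a prescribed tail. In Section \ref{sec:2} we find local models for the exact differentials near a suitable tail, and we compute the cohomology of the strata. In Section \ref{sec:3} we count points. With $t=1/q$, the number of points divided by $q^{3g-3}$ begins as follows for large $g$:

\begin{center}
\renewcommand\arraystretch{1.3}
\begin{tabular}{c|l}
ordinary&$1+t^2+2t^4+3t^6+\cdots$\\
$a=1$&$t+t^2+2t^3+2t^4+4t^5+4t^6+\cdots$\\
$a=2$&$t^3+t^4+3t^5+3t^6+\cdots$\\
$a=3$&$t^6+\cdots$\\ \hline
$\mm_g$&$1+t+2t^2+3t^3+5t^4+7t^5+11t^6+\cdots$
\end{tabular}
\end{center}

\section{Curves with a prescribed tail}\label{sec:1}

Let $k$ be an algebraic closure of $\mathbb F_p$ and let $\ell\ne p$ be a prime. We work with separated Deligne--Mumford stacks of finite type over $k$ and with bounded constructible $\ql$-complexes. Functors on these complexes are derived, and Tate twists are omitted. We write $D^{\ge d}$ and ${}^pD^{\ge d}$ for the usual and the perverse $t$-structure.\e

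\nt{\bf Definition. }Let $K$ be a complex on a smooth stack $X$ of pure dimension. We say that $K$ has {\it depth at least $d$}, and we write $\dep K\ge d$, if $K\in{}^pD^{\ge \dim X+d}$. For instance, $\dep\ql\ge0$.

\begin{lem}\label{depth}
Suppose that $\dep K\ge d$.
\begin{enumerate}
\item If $i\colon Z\to X$ is locally closed of codimension $c$, then $i^!K\in D^{\ge d+c}$, and $\dep i^!K\ge d+c$ if $Z$ is smooth. In particular $K\in D^{\ge d}$.
\item If $K$ is in $D^{\ge m}$ outside a closed set of codimension $\ge m-d$, then $K\in D^{\ge m}$.
\item The bound $\dep\ge d$ is preserved by pull-back along any morphism of smooth stacks, by $f_*$ if $f$ is an open immersion or is proper and flat, and by $f_!$ if $f$ is an affine open immersion.
\item If $f$ is smooth and affine of relative dimension $e$, then $\dep f_!K\ge d+e$.
\end{enumerate}
\end{lem}

\begin{proof}
These are the estimates of \cite[4.1, 4.2.4]{bbd}. Item 2 follows from item 1 by the localization triangle. By Artin's theorem $f_!$ is left $t$-exact for $f$ affine; with $\ql$-coefficients it suffices that $f$ be affine on coarse spaces. Hence, restriction to a closed subset locally defined by $c$ equations lowers perverse degrees by at most $c$. The assertion on pull-backs follows by factoring a morphism, locally, through its graph.
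\end{proof}

\subsection{Logarithmic differentials}
We first need some convexity of the moduli spaces of smooth curves. The argument is in the spirit of \cite{di}, \cite{lo}. Differentials fixed by the Cartier operator play the role of the real-normalized differentials of \cite{gk}, and the idea of trivializing an ample class on a stratum of differentials comes from D. Chen's work, see \cite{ch}.

\begin{prop}\label{convex}
Let $S$ be smooth, $n\ge1$, and let $\op{pr}\colon \mm_{h,n}\times S\to S$ be the projection. If $\dep K\ge d$, then $\dep \op{pr}_!K\ge d+h/3$.
\end{prop}

\begin{proof}
Suppose first that $n=2$ and $h\ge1$. On a family of stable curves with two marked points $P,Q$, and possibly others, consider the sections $\eta$ of $\omega(P+Q)$ that have residues $1,-1$ and are fixed by the Cartier operator. Write locally $\eta=\eta_0+\sum b_i\eta_i$, where $\eta_1,\dots,\eta_h$ is a basis of the Hodge bundle. The condition has the form
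$$
b_j^p=c_j+\sum\nolimits_i v_{ji}b_i,\qquad 1\le j\le h,
$$
so that these forms are parametrized by a scheme finite over the base.

Let $Z\to\mm_{h,2}$ parametrize such a form together with an ordering of its $2h$ zeros. This morphism is finite. Moreover, $Z$ is locally defined by $3h$ equations in a stack that is smooth of relative dimension $3h$. Hence the morphism is flat and surjective, and $K$ is a direct summand of the direct image of its pull-back to $Z\times S$. We stratify $Z$ according to the coincidences among the zeros. A stratum $\Sigma$ with $c\ge1$ distinct zeros is locally defined by $2h-c$ further equations, so the pull-back of $K$ to $\Sigma\times S$ lies in ${}^pD^{\ge \dim S+d+h}$.

We claim that the coarse space of $\Sigma$ is affine. The zeros $z_1,\dots,z_c$ are different from $P,Q$, and $\Sigma$ is finite over $\mm_{h,2+c}$. Take a normal projective scheme $\overline V$, finite over $\mb_{h,2+c}$, whose interior $V$ is dense and is a finite cover of $\Sigma$. Put $L=\omega(P+Q+\sum z_j)$. The Deligne pairing $\langle L,L\rangle$ is ample on $\mb_{h,2+c}$ (\cite{co}; this also follows from \cite[5.18]{mu} by attaching fixed curves to the marked points). Over $V$, the section $\eta$ of $L$ has divisor $\sum(m_j+1)z_j$, and $z_j^*L$ is trivialized by the residue. This gives a nowhere vanishing section $\sigma$ of $\langle L,L\rangle$ on $V$.

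Over the local ring of a boundary divisor of $\overline V$, the form $\eta$ remains regular, by the finiteness above. Its divisor is thus $\sum(m_j+1)z_j+\Phi$ with $\Phi$ effective and vertical, and $\sigma$ has order $\deg(L|_\Phi)\ge0$. Therefore $\sigma$ is regular on $\overline V$, and $V$ is the complement of a Cartier divisor in the affine scheme $\{\sigma\ne0\}$. The claim follows from Chevalley's theorem.

Artin's theorem now gives $\dep\op{pr}_!K\ge d+h$. The same bound holds for $n>2$, since $\mm_{h,n}\to\mm_{h,2}$ is affine. For $f\colon\mm_{h,2}\to\mm_{h,1}$, the complex $f_!\ql$ has $\ql[-2]$ as a direct summand, so for $n=1$ we get the bound $d+h-2$. This suffices if $h\ge3$. The remaining cases follow from the fact that $\mm_{0,n}$, $\mm_{1,1}$ and $\mm_2$ have affine coarse spaces \cite{ig}.
\end{proof}

\subsection{Smooth tails}
We fix $h\ge3$ and a smooth pointed curve $(A,P)$ of genus $h$ without non-trivial automorphisms. Consider products $X=\prod_j\mb_{g_j,n_j}$ with all $n_j\ge1$; their points are possibly disconnected stable curves.\e

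\nt{\bf Notation. }A {\it tail} of such a curve is a component of its normalization that has exactly one special point and is isomorphic to $(A,P)$. We denote by $Y(X)\subseteq X$ the closed set of curves having a tail, and we put
$$
\mathbf H^i(X,K):=H^i(X,Y(X);K)=H^i_c(X\setminus Y(X),K).
$$
We keep the name $K$ for the pull-backs of $K$. Note that $\xi^{-1}Y(X)=Y(X')$ for every morphism $\xi\colon X'\to X$ that glues pairs of marked points.

\begin{teor}\label{smooth}
If $n\ge1$, $g\ge2hm(m+1)$ and $\dep K\ge0$, then $\mathbf H^i(\mb_{g,n},K)=0$ for $i<m$.
\end{teor}

\begin{proof}
Put $N=h(m+1)$ and $w(X)=\sum_j(g_j-N)$. We prove by induction on $i<m$ that
$$
w(X)\ge 2Ni,\quad\dep K\ge0\ \Longrightarrow\ \mathbf H^i(X,K)=0 .
$$
This is trivial for $i<0$. For $i\ge0$ the induction hypothesis says that
\begin{equation}\label{ih}
j\ge1,\quad w(X')\ge2N(i-j),\quad \dep K'\ge j\ \Longrightarrow\ \mathbf H^i(X',K')=0.
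\end{equation}
We first prove that two restriction maps are injective on $\mathbf H^i$. In these two steps we only assume that $w(X)\ge 2Ni-h$, and that $X$ has a distinguished factor $\mb_{\gamma,n}$ with $\gamma\ge hm$. The other factors are left unchanged.\e

\nt{\bf Step 1. Creating a node. }This is a version with coefficients of Harer's argument with cut systems \cite{ha}. Let $X_c$ have distinguished factor $\mb_{\gamma-c,n+2c}$, and let $\xi_c\colon X_c\to X$ be the gluing map. Let $\cc^c$ be the summand of $\xi_{c*}\ql$ on which the exchanges of branches act trivially and the permutations of the nodes act by the sign. The alternating sums of restrictions make $\cc^\bullet$ a complex, with $\cc^0=\ql$.

Its stalk at a curve with dual graph $\Gamma$ in the distinguished factor is the augmented cochain complex of the simplicial complex of non-disconnecting sets of edges of $\Gamma$. These are the independent sets of a matroid of rank $b=b_1(\Gamma)$. Hence, the stalk has cohomology only in degree $b$ \cite{bj}.

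The part of $X\setminus Y(X)$ with graph $\Gamma$ is a finite quotient of $\prod_v\mm'_v\times S$, where $S$ comes from the other factors. Here $\mm'_v$ is $\mm_{h_v,n_v}$, with the point $(A,P)$ removed if $(h_v,n_v)=(h,1)$. By Proposition \ref{convex}, the direct image with compact supports along $\mm'_v$ raises the depth by at least $h_v/h$; when a point is removed, use also the localization triangle and Lemma \ref{depth}(3). Since $b+\sum h_v/h\ge\gamma/h\ge m$, we get $\mathbf H^i(X,\cc^\bullet\otimes K)=0$.

For $c\ge2$ we have $\mathbf H^{i-c+1}(X_c,K)=0$, by (\ref{ih}) with $j=c-1$. The filtration of $\cc^\bullet$ by degrees then shows that $\mathbf H^i(X,K)\to \mathbf H^i(X_1,K)$ is injective.\e

\nt{\bf Step 2. Merging two marked points. }Suppose that $n\ge3$. Let $f\colon X\to X_0$ forget the last point, and let $\sigma$ be the section along which the last two points coincide. We claim that $\sigma^*\colon\mathbf H^i(X,K)\to\mathbf H^i(X_0,K)$ is injective. We must show that $H^i_c(\,\cdot\,,K)$ vanishes on $X\setminus(Y(X)\cup\sigma)$, which is the disjoint union of
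$$
f^{-1}Y(X_0)\setminus Y(X)\qquad\mbox{and}\qquad f^{-1}(X_0\setminus Y(X_0))\setminus\sigma .
$$

In the first set, the curve in $X_0$ has exactly one tail and the last point lies on it. Thus, this set is $(X'\setminus Y(X'))\times(A\setminus P)$, where $X'$ has distinguished factor $\mb_{\gamma-h,n}$. Since $A\setminus P$ is affine, (\ref{ih}) applies with $j=1$.

The second set contributes $\mathbf H^i(X_0,K_1)$, where $K_1=(f|_{X\setminus\sigma})_!K$. By Lemma \ref{depth} we have $\dep K_1\ge0$. Where the distinguished curve is smooth, $f|_{X\setminus\sigma}$ is affine and $\dep K_1\ge1$. Now, $K_1$ is an iterated extension of the complexes $u_{\Gamma*}u_\Gamma^!K_1$, where $u_\Gamma$ is the inclusion of the stratum with graph $\Gamma$. If $\Gamma$ has $c$ edges, then $u_\Gamma^!K_1$ has depth at least $j=\max(c,1)$. Hence, $u_{\Gamma*}u_\Gamma^!K_1$ is a summand of the direct image, under the gluing map $X_\Gamma\to X_0$, of a complex of depth at least $j$. Since $w(X_\Gamma)\ge 2Ni-h-cN$, (\ref{ih}) applies again.\e

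\nt{\bf Step 3. Moving the tail. }Suppose that $w(X)\ge2Ni\ge0$. Then some factor has genus at least $N$. We apply Step 1 to it $h$ times, and then Step 2 to the new marked points $2h-1$ times. We obtain a map $X_0\to X$ that attaches a fixed curve $A_0\in\mb_{h,1}$ and is injective on $\mathbf H^i$.

Choose a smooth connected projective curve $T\to\mb_{h,1}$ with points $t_0,t_1$ mapping to $A_0,A$. Our map factors through the map of pairs
$$
(X_0\times T,\ Y(X_0)\times T\cup X_0\times t_1)\longrightarrow (X,Y(X)).
$$
The $H^i$ of the first pair vanishes by (\ref{ih}) with $j=1$, because $T\setminus t_1$ is affine. Therefore $\mathbf H^i(X,K)=0$.
\end{proof}

\subsection{Singular tails}

\begin{teor}\label{tail}
Let $D$ be any stable one-pointed curve of genus $h\ge3$. Let $n\ge1$, $g\ge2hm(m+1)$, and let $K$ be a complex on $\mb_{g,n}$ with $\dep K\ge0$. If the stalks of $K$ lie in $D^{\ge m}$ at all curves $C\cup D$ with $C\in\mb_{g-h,n+1}$, then $\rg(\mb_{g,n},K)\in D^{\ge m}$.
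\end{teor}

\begin{proof}
We use induction on $m$, the case $m\le0$ being trivial. Let $i<m$, $X=\mb_{g,n}$ and $Y=Y(X)$. By Theorem \ref{smooth}, $H^i(X,K)$ injects into $H^i(Y,K)$.

Let $\xi_c\colon X_c=\mb_{g-ch,n+c}\to Y$ attach $c$ copies of $A$. The sign parts of the sheaves $\xi_{c*}\ql$, $c\ge1$, form a resolution of the constant sheaf on $Y$, since their stalks are the cochains of the simplex on the set of tails. By induction, $H^{i-c+1}(X_c,K)=0$ for $c\ge2$. Hence, $H^i(X,K)$ injects into $H^i(X_1,K)$.

This injection factors through $H^i(X_1\times T,K)$, where $T\to\mb_{h,1}$ is a smooth connected projective curve passing through $A$ and having a point $t$ that maps to $D$. On $X_1\times t$ the complex $K$ lies in $D^{\ge m}$. The direct image with compact supports $K'$ of $K$ along $T\setminus t$ has depth at least one, and $K'[1]$ satisfies the hypotheses on $X_1$ with $m-1$ in place of $m$. Thus $H^i(X_1\times T,K)=0$.
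\end{proof}

\section{Exact differentials}\label{sec:2}

For a family of nodal curves $\pi\colon\cc\to S$, with relative Frobenius $F\colon\cc\to\cc^{(p)}$, let $B=F_*\oo_{\cc}/\oo_{\cc^{(p)}}$. This sheaf is flat over $S$, it commutes with base change, and it has Euler characteristic zero on the fibres. For smooth curves, $d$ identifies $B$ with the bundle of locally exact differentials, and $B$ is its own Serre dual \cite{ra}. For a nodal curve $C$ it is the direct image of the corresponding bundle on the normalization. Hence, $a(C):=h^0(B)$ is the sum of the $a$-numbers of the normalized components.\e

\nt{\bf Notation. }We denote by $\qq$ the coherent sheaf on $S$ such that $\mathcal Hom(\qq,M)=\pi_*(B\otimes M)$, functorially in $M$. Its fibre at $C$ has dimension $a(C)$. We give the stratum $\mm_{g,n}^{(r)}$ of $a$-number $r$ the structure defined by the Fitting ideals of $\qq$.

\subsection{Local models}\label{models}
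Along a section in the smooth locus, with local coordinate $z$, a meromorphic section of $B$ has an expansion
$$
f=\sum_{n>0,\ p\nmid n}\left(x_nz^n+\frac{y_n}nz^{-n}\right),\qquad \op{Res}f\,df'=\sum_n(y_nx'_n-x_ny'_n).
$$

Let $S$ be a variety, $C$ a closed fibre and $e=a(C)$. Choose smooth points $o_1,\dots,o_e$ of $C$ such that $f\mapsto(x_1(o_i))_i$ is an isomorphism $H^0(B)\to k^e$. They can be chosen outside any given finite set. After an \'etale localization we extend them to disjoint sections with local coordinates.

If a section of $B$ on $C$ has at most simple poles, located at the $o_i$, then it is regular: pair it with $H^0(B)$ and use the residue theorem. Hence, a section with poles of order $<p$ at the $o_i$ is determined by the $e(p-1)$ coefficients $x_1(o_i)$ and $y_n(o_i)$, $1<n<p$. The sheaf of these sections has Euler characteristic $e(p-1)$. Thus its $H^1$ vanishes and these coefficients are free coordinates, and this remains true over $S$ after shrinking. We obtain sections $f_1,\dots,f_e$ over $S$, with at most simple poles at the $o_i$, and a matrix $T_0$ such that
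$$
x_1(o_i)(f_j)=\delta_{ij},\qquad y_1(o_i)(f_j)=-(T_0)_{ij}.
$$
The matrix $T_0$ is symmetric by the residue theorem, and it vanishes at $C$.

Let now $R$ be a complete noetherian local ring over $S$, with residue field $k$. Take disjoint sections $P_j,Q_j$ ($1\le j\le\nu$) and $P_j$ ($\nu<j\le\nu'$) of the smooth locus of $\cc_R$, away from the $o_i$ and with formal coordinates. We form a curve over $R[[s_1,\dots,s_{\nu'}]]$ by the usual sewing construction (cf. \cite{tuy}). For $j\le\nu$ we join $P_j$ and $Q_j$ by the equation $zz'=s_j$. For $j>\nu$ we replace the disc at $P_j$ by the disc with coordinate $z+s_j/z$. In our applications the result is a stable pointed curve, so that this formal family is algebraic.

\begin{lem}\label{sew}
Let $J$ be the infinite matrix whose $i$-th column lists the coefficients $x_n$ of $f_i$ at the points $P_j,Q_j$. For the sewn family, $\qq$ is the cokernel of
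$$
T=T_0+J^t\Delta J.
$$
Here $\Delta$ is symmetric and has finitely many non-zero entries modulo each power of the ideal $(s)$. Modulo $(s)^2$ it is the bilinear form
\begin{equation}\label{lin}
\sum_{j\le\nu}s_j\bigl(x_1(P_j)x'_1(Q_j)+x_1(Q_j)x'_1(P_j)\bigr)+\sum_{j>\nu}s_j\,x_1(P_j)x'_1(P_j).
\end{equation}
\end{lem}

\begin{proof}
It suffices to identify $H^0(B\otimes M)$ with the kernel of $T$ on $M^e$, functorially for $M$ of finite length. So we work over artinian quotients of $R[[s]]$.

Let $\Sigma$ consist of the $o_i,P_j,Q_j$ and of enough further sections to make $\cc_R\setminus\Sigma$ affine. Put $H=\Gamma(\cc_R\setminus\Sigma,B)$. For $f\in H$, let $\xi=(x_1(o_i))$ and $\eta=(y_1(o_i))$, and let $x,y$ denote all its remaining coefficients along $\Sigma$. The vector $y$ has finite support. On the closed fibre, the map $f\mapsto(\xi,y)$ is injective, and it has index zero because $\chi(B)=0$. By flatness it is bijective. Since $H$ is isotropic for the sum of the residue pairings, we have
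$$
\eta=-T_0\xi-J^ty,\qquad x=J\xi+Gy,
$$
with $G$ symmetric, where $J$ has been extended to all the coefficients $x$.

A section of $B$ on the sewn curve is an element of $H$ satisfying local conditions along $\Sigma$. At a node, the completion of $B$ has the topological basis $z^n,z'^n$ with $p\nmid n$, and $z^n=s_j^nz'^{-n}$. So the conditions are
$$
y_n(Q_j)=ns_j^nx_n(P_j),\qquad y_n(P_j)=ns_j^nx_n(Q_j).
$$
For $j>\nu$, the expansion at $P_j$ must lie in the span of the $(z+s_j/z)^n$. This span is isotropic, by the invariance of the residue. It is therefore the graph of a symmetric map $x\mapsto y$, which has finitely many non-zero entries since $s_j$ is nilpotent. Modulo $s_j^2$ this map is $y_1=s_jx_1$, with $y_n=0$ for $n>1$.

Altogether, the conditions are $\eta=0$ and $y=\delta x$, with $\delta$ symmetric and congruent to (\ref{lin}). They amount to $y=\Delta J\xi$ and $T\xi=0$, where $\Delta=(1-\delta G)^{-1}\delta$.
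\end{proof}

\begin{cor}\label{exist}
For every $\alpha\ge2$ there is a smooth curve over $k$ of genus $\alpha^2-\alpha+1$ and $a$-number $\alpha$.
\end{cor}

\begin{proof}
Start with $\alpha$ disjoint supersingular elliptic curves, so that $e=\alpha$ and $T_0=0$. Join each pair of them by two nodes, and modify one disc on each curve. By (\ref{lin}), the subscheme $T=0$ is formally smooth, and none of the parameters of the nodes vanishes identically on it. Its generic fibre is as required, and we can specialize it to $k$.
\end{proof}

\nt{\bf Definition. }A point of a regular scheme, at which $\qq$ has a fibre of dimension $a$, is {\it transversal} if the Fitting stratum through it is regular of codimension $a(a+1)/2$ at that point.\e

This property ascends and descends along regular morphisms. By Lemma \ref{sew} with $\nu'=0$, the stratum through a closed point of $\mm_{g,n}$ is locally defined by $T_0=0$. The point is transversal iff $T_0$ is a smooth map to the space of symmetric matrices. Thus, the transversal points form an open substack $\mm_{g,n}^{\rm tr}$.

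\subsection{Curves with a tail of large $a$-number}
We fix integers $m\ge1$ and $0\le r\le m$. For a coherent sheaf $\qq$, let $\rho$ be the projection to the base from the Grassmannian of rank $r$ locally free quotients of $\qq$. Let $W$ be the dual of the universal quotient. For a family of smooth curves, $W$ is the universal $r$-dimensional space of exact regular differentials. The monomials $c$ in the Chern classes $c_1,\dots,c_r$ of $W$ define a triangle
\begin{equation}\label{tri}
\kk\longrightarrow\bigoplus_{\deg c<m}\ql[-\deg c]\longrightarrow\rho_*\ql\longrightarrow\kk[1],
\end{equation}
where $\deg$ is the cohomological degree. The formation of $\kk$ commutes with base change.

\begin{lem}\label{kk}
We have $\kk\in D^{\ge0}$, and the stalk of $\kk$ lies in $D^{\ge m}$ wherever the fibre of $\qq$ has dimension $a\ge r+m$. On $\mm_{g,n}$ we have $\dep\kk\ge-r^2$.
\end{lem}

\begin{proof}
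The first assertion is clear. The second holds because the cohomology of $\op{Gr}(r,a)$ is $\ql[c_1,\dots,c_r]$ up to degree $2(a-r)$. For the third, $\qq$ is locally the cokernel of a square matrix. By Lemma \ref{depth}(3) we may replace $\mm_{g,n}$ by the space of all $e\times e$ matrices. There the source of $\rho$ is smooth of dimension $e^2-r^2$, and $\rho$ is semismall onto its image, because $a^2-r^2\ge2r(a-r)$.
\end{proof}

Our aim is to apply Theorem \ref{tail} to $\iota_*\kk$, where $\iota\colon\mm_{g,n}\to\mb_{g,n}$ is the inclusion. The difficulty is that the strata are not transversal to the boundary, so the stalks of $\iota_*\kk$ cannot be read from those of $\kk$. We shall restore transversality, after a blow-up, by using a tail with many nodes. Put
$$
\mu=m^2+m,\quad \alpha=\mu+2m,\quad h_1=\alpha^2-\alpha+1,\quad\nu=20\mu^2,\quad h=h_1+\nu.
$$
Then $\alpha\le2\mu$, $h_1\le4\mu^2$ and $h\le24\mu^2$. We assume that $g\ge48(m+1)^8$, so that $g\ge 2h\mu(\mu+1)$.

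Fix a smooth pointed curve $(D_1,P_0)$ of genus $h_1$ and $a$-number $\alpha$. Let $\pp$ be the variety of configurations $\mathbf P=(P_j,Q_j)_{j\le\nu}$ of distinct points of $D_1\setminus P_0$. Let $D_{\mathbf P}$ be the curve of genus $h$ obtained by identifying each $P_j$ with $Q_j$. We have a morphism
$$
\ww:=\mb_{g-h,n+1}\times\pp\longrightarrow\mb_{g,n},\qquad (C,\mathbf P)\mapsto C\cup D_{\mathbf P}.
$$

\begin{prop}\label{local}
For all closed points of $\ww$ outside a closed set of codimension at least $\mu$, the image $x\in\mb_{g,n}$ satisfies:
\begin{enumerate}
\item $x$ is not in the closure of $\mm_{g,n}\setminus\mm_{g,n}^{\rm tr}$.
\item $(\iota_*\kk)_x\in D^{\ge m}$.
\end{enumerate}
\end{prop}

\begin{proof}
The stable curves whose $p$-rank is at most the genus minus $c$ have codimension $c$ \cite[Theorem 2.3]{fg}. Hence, we may discard the curves $C$ with $a(C)\ge\mu$.

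Fix $C_0$ with $a(C_0)<\mu$. We apply the construction of paragraph \ref{models} on a connected \'etale neighbourhood $S$ of $C_0\cup D_1$ in $\mb_{g-\nu,n}$. Here $e=\alpha+a(C_0)<3\mu$. Let $S^\circ\subseteq S$ be the locus of smooth curves. Let $S_1\subseteq S$ be the branch, through our point, of the locus of the curves $C\cup D_1$; it has codimension $3h_1-1$. The pairs $(y,\mathbf P)\in S_1\times\pp$ with $\mathbf P$ disjoint from the $o_i$ form an \'etale chart of $\ww$. These charts cover the part of $\ww$ that remains, so it suffices to work in one of them.\e

\nt{\bf Step 1. A modification of $S$. }We may assume that there is a section $\tau$ of the smooth locus, disjoint from the $o_i$ and with a local coordinate, that lies on $D_1$ over $S_1$. Remove the nodes and the $o_i$ from the family, and let $\dd$ be the union of the connected components of the fibres that meet $\tau$. This set is open (EGA IV, 15.6.5) and it has geometrically irreducible fibres.

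The Taylor coefficients of $f=(f_1,\dots,f_e)$ along $\tau$ are row vectors, and they generate a submodule of $\oo_S^e$. Over $S^\circ$ it is the whole module, because the $f_i$ are independent on each fibre and these fibres are irreducible. Choose a proper birational map $S'\to S$, with $S'$ normal, which is an isomorphism over $S^\circ$ and such that these rows generate a locally free submodule $\mathcal L\subseteq\oo_{S'}^e$.

Locally, let the rows of the matrix $U$ be a basis of $\mathcal L$, and put $f'=fU^{-1}$. The Taylor coefficients of $f'$ along $\tau$ are regular and generate $\oo_{S'}^e$. A polar divisor of $f'$ on $\dd\times_SS'$ would be a union of fibres, and so it would meet $\tau$. Hence $f'$ is regular there. Consequently, for every $y'\in S'$ over $S_1$, the forms $\omega_i=df'_i$ are linearly independent rational differentials on $D_1$, regular away from $P_0$ and the $o_i$.

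Modifying $S'$ further, we may assume that the graph of $U^{-t}T_0U^{-1}$ over $S^\circ$ extends to a Lagrangian subbundle $\Lambda\subseteq\mathcal L^\vee\oplus\mathcal L$. We claim that
\begin{equation}\label{deep}
\dim\bigl(\Lambda_{y'}\cap(k^e\oplus0)\bigr)\ge2\alpha-e>2m,\qquad\mbox{ for }y'\mbox{ over }y\in S_1.
\end{equation}
In fact, $H^0(D_1,B)$ is a subspace of dimension $\alpha$ of $\ker T_0(y)$, and $U(y')$ is injective on it. Pull back to a discrete valuation ring $O$ centred at $y'$, with generic point in $S^\circ$. We can choose bases such that $O^\alpha\subseteq O^e$ lifts this subspace and $U=\op{diag}(1_\alpha,U_2)$. The vectors $\xi\in O^\alpha$ for which the last $e-\alpha$ entries of $T_0\xi$ vanish form a direct summand of rank at least $2\alpha-e$. For them, $(\xi,T_0\xi)$ lies in $\Lambda$ and reduces to $(\bar\xi,0)$. This proves (\ref{deep}).\e

\nt{\bf Step 2. The points to be discarded. }For a non-zero quadratic form $\phi=\sum_{a\le b}\phi_{ab}X_aX_b$ and a point $y'$ over $S_1$, put
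$$
\beta_\phi(P,Q)=\sum_{a\le b}\phi_{ab}\bigl(\omega_a(P)\omega_b(Q)+\omega_b(P)\omega_a(Q)\bigr).
$$
Since the $\omega_a$ are independent, $\beta_\phi$ vanishes identically only if $p=2$ and $\phi$ is the square of a linear form.

We discard $(y,\mathbf P)$ if there are $y'$ over $y$ and $\phi$ with $\beta_\phi\not\equiv0$ such that $\beta_\phi(P_j,Q_j)=0$ for at least $\nu-m$ values of $j$. For fixed $y'$ and $\phi$, this condition has codimension at least $\nu-m$ in $\pp$. The points $y'$ depend on at most $\dim S_1+3h_1$ parameters. Hence, the discarded set has codimension at least
$$
\nu-m-e(e+1)/2-3h_1\ge\mu .
$$
We discard its closure too.\e

\nt{\bf Step 3. The local structure. }Let $(y,\mathbf P)$ be one of the remaining points. Choose further points $P_j\in D_1$, $\nu<j\le\nu'$, such that for no $y'$ over $y$ does a non-zero combination of the $\omega_a$ vanish at all of them. Finitely many suffice, by noetherianity.

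Let $R=\widehat\oo_{S,y}[[u]]$, where the $2\nu$ variables $u$ move the points of $\mathbf P$. Sewing gives a formally smooth, hence regular, morphism $\spec R[[s]]\to\mb_{g,n}$. For a closed point $y'$ over $y$, put $R'=\widehat\oo_{S',y'}$. By Step 1 we have $J=J'U$ with $J'$ regular. Thus, over $R'[[u,s]]$, Lemma \ref{sew} gives
$$
T=T_0+U^t\Theta U,\qquad \Theta=J'^t\Delta J'.
$$
Over $S^\circ$ this matrix is congruent to $U^{-t}T_0U^{-1}+\Theta$.

Choose a symplectic basis near $y'$ in which $\Lambda$ is constant. The graph of $-\Theta$ then defines a map $\theta$ from $\spec R'[[u,s]]$ to the Lagrangian Grassmannian $\op{LG}$. On $\op{LG}$ there is a coherent sheaf $\qq$ describing the intersection with the constant Lagrangian. It is locally the cokernel of a smooth map to the symmetric matrices, so that all points of $\op{LG}$ are transversal. Over $S^\circ$, the sheaf $\qq$ of the sewn family is its pull-back under $\theta$.

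We claim that for every $I\subseteq\{1,\dots,\nu\}$ with $|I|\le m$, the morphism
\begin{equation}\label{reg}
\spec R'[[u,s]]\longrightarrow S'\times \op{LG}\times\mathbb A^I
\end{equation}
given by $\theta$ and $(s_j)_{j\in I}$ is regular. It suffices to check that, at the closed point, the derivatives $\partial\Theta/\partial s_j$ with $j\notin I$ span the symmetric matrices. A linear form that kills them is a quadratic form $\phi$. By (\ref{lin}), $\beta_\phi(P_j,Q_j)=0$ for all $j\le\nu$ outside $I$. If $\phi\ne0$, Step 2 shows that $\phi=(\sum b_aX_a)^2$. Then, by (\ref{lin}) again, $\sum b_a\omega_a$ vanishes at all $P_j$ with $j>\nu$, which is impossible.

Since $S'\to S$ is proper, every point of $\spec R[[s]]$ over $S^\circ$ comes from $\spec R'[[u,s]]$ for some $y'$. It is therefore transversal, and this proves item 1.\e

\nt{\bf Step 4. The stalk. }We use the finiteness and regular base change theorems for excellent schemes \cite{ilo}. By these, and by proper base change for $S'\to S$, it suffices to prove that $\rg(V,\theta^*\kk)\in D^{\ge m}$ for each $y'$. Here $V\subseteq\spec R'[[u,s]]$ is the open set over $S^\circ$ where $s_1\cdots s_\nu\ne0$.

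For $0\le j\le\nu$ and $I\subseteq\{1,\dots,j\}$ with $|I|\le m$, let $V_{I,j}$ be the subscheme over $S^\circ$ where $s_i=0$ for $i\in I$ and $s_{j+1}\cdots s_\nu\ne0$. We prove by descending induction on $j$ that
$$
\rg(V_{I,j},\theta^*\kk)\in D^{\ge m-|I|}.
$$
For $|I|=m$ this is trivial. For $j=\nu$, the regularity of (\ref{reg}) and the K\"unneth formula identify this complex with the tensor product of two stalks. One is the stalk at $y'$ of the direct image of $\ql$ under $S^\circ\to S'$. The other is the stalk of $\kk$ at the image of the closed point under $\theta$, and it lies in $D^{\ge m}$ by (\ref{deep}) and Lemma \ref{kk}.

In the remaining cases, the regularity of (\ref{reg}) for $I\cup\{j+1\}$ gives a Gysin triangle
$$
\rg(V_{I,j+1},\theta^*\kk)\to\rg(V_{I,j},\theta^*\kk)\to\rg(V_{I\cup\{j+1\},j+1},\theta^*\kk)[-1],
$$
which completes the induction. Since $V=V_{\emptyset,0}$, item 2 is proved.
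\end{proof}

\begin{teor}\label{van}
Let $n\ge0$, $r\le m$ and $g\ge48(m+1)^8$. Then the complement of $\mm_{g,n}^{\rm tr}$ in $\mm_{g,n}$ has codimension at least $m^2+m$, and $\rg(\mm_{g,n}^{\rm tr},\kk)\in D^{\ge m-1}$.
\end{teor}

\begin{proof}
We may assume that $n\ge1$. In fact, everything is pulled back under the smooth proper map $\mm_{g,1}\to\mm_g$, and the direct image of $\ql$ under this map has $\ql$ as a summand.

Suppose that the complement has a component of codimension $c<\mu$, with closure $Z\subseteq\mb_{g,n}$. The inverse image of $Z$ in $\ww$ has codimension at most $c$ at each of its points, so it is empty by Proposition \ref{local}. Let $K$ be the intersection complex of $Z$, shifted so as to have depth zero. Then $H^c(\mb_{g,n},K)=IH^0(Z)\ne0$. This contradicts Theorem \ref{tail}, applied with $\mu$ in place of $m$ and with any $D=D_{\mathbf P}$.

The pull-back of $\iota_*\kk$ to $\ww$ has depth at least $-m^2$. By Proposition \ref{local} and Lemma \ref{depth}(2), it lies in $D^{\ge m}$ everywhere. Theorem \ref{tail}, applied to $\iota_*\kk[-m^2]$ and $\mu$, gives $\rg(\mm_{g,n},\kk)\in D^{\ge m}$. By Lemma \ref{depth}(1), the cohomology of $\kk$ with supports outside $\mm_{g,n}^{\rm tr}$ lies in $D^{\ge m}$ too, and the result follows.
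\end{proof}

\subsection{Cohomology of the strata}
Let $\mathcal R=\ql[\kappa_1,\kappa_2,\dots;\psi_1,\dots,\psi_n]$, with $\deg\kappa_j=2j$ and $\deg\psi_j=2$. The $\kappa_j$ are pulled back from $\mm_g$. The map $\mathcal R\to H^*(\mm_{g,n},\ql)$ is an isomorphism in degrees up to $(2g-2)/3$, by the theorems of Harer and Madsen--Weiss; see \cite{ae} for this form of the statement in characteristic $p$.

\begin{teor}\label{main}
Let $r,i,n\ge0$ and $g\ge48(r+i+5)^8$. The stratum $\mm_{g,n}^{(r)}$ is irreducible and normal, of codimension $r(r+1)/2$, and the map
$$
\ql[\kappa_2,\kappa_4,\dots;\,\psi_1,\dots,\psi_n;\,c_1,\dots,c_r]\longrightarrow H^*(\mm_{g,n}^{(r)},\ql)
$$
is an isomorphism in degree $i$.
\end{teor}

\begin{proof}
Fix $b$ with $g\ge48(b+5)^8$ and put $m=b+4$. We treat together all pairs with $r+i\le b$. Let $X_r=\mm_{g,n}^{(r)}\cap\mm_{g,n}^{\rm tr}$, and let $G_r$ be the Grassmannian of rank $r$ quotients of $\qq$ over $\mm_{g,n}^{\rm tr}$. By Theorem \ref{van} and (\ref{tri}),
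\begin{equation}\label{gr}
H^*(G_r)=\mathcal R[c_1,\dots,c_r]\quad\mbox{ in degrees }\le b+1.
\end{equation}
The local model given by the symmetric matrices shows that $G_r$ is smooth. It contains $X_r$ as an open set. Its part over $X_{r+u}$ is a $\op{Gr}(r,r+u)$-bundle, smooth of codimension $u(u+1)/2$. Let $Z=G_r\setminus X_r$.

On $X_r$, the Cartier operator on the Hodge bundle $E$ and the self-duality of $B$ give an exact sequence
$$
0\to W\to E\to E^{(p)}\to W^\vee\to0 .
$$
By Mumford's formula \cite{mu2} we get, for every odd $j$, the relation
$$
(1-p^j)\frac{B_{j+1}}{(j+1)!}\,\kappa_j=2\op{ch}_j(W),
$$
where the Bernoulli number $B_{j+1}$ is not zero. Let $\mathcal I_r\subseteq \mathcal R[c_1,\dots,c_r]$ be the ideal generated by these relations. The quotient $\mathcal R_r$ is the polynomial ring of the statement. Euler's identity
$$
\sum_{u\ge0}\frac{t^{u(u+1)/2}}{(1-t)\cdots(1-t^u)}=\prod_{j\ \rm odd}(1-t^j)^{-1}
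$$
translates into the following equality for the graded pieces:
\begin{equation}\label{euler}
\dim \mathcal I_r^{\,j}=\sum_{u\ge1}\dim\bigl(\mathcal R_{r+u}\otimes H^*(\op{Gr}(r,r+u))\bigr)^{j-u(u+1)}.
\end{equation}

We show that $\mathcal R_r^i\to H^i(X_r)$ is bijective by induction on $i$, counting dimensions in the manner of \cite{ab}. The Gysin spectral sequence computes $H^*_Z(G_r)$ from the strata with $u\ge1$. In total degree $j\le i+1$ its terms are known by induction, and they are those in (\ref{euler}). Hence, for $j\le i+1$, the group $H_Z^j(G_r)$ vanishes if $j$ is odd, and it has dimension at most $\dim\mathcal I_r^{\,j}$, with equality if $j\le i$.

If $i$ is even, then $H^{i-1}(X_r)=0$ and we have an exact sequence
$$
0\to H^i_Z(G_r)\to H^i(G_r)\to H^i(X_r)\to0.
$$
By (\ref{gr}), the map $\mathcal R_r^i\to H^i(X_r)$ is onto, and both sides have the same dimension.

If $i$ is odd, then $H^i(X_r)$ is the kernel of $H^{i+1}_Z(G_r)\to H^{i+1}(G_r)$. The image of this map contains $\mathcal I_r^{\,i+1}$. So the map is injective, and $H^i(X_r)=0$.

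Finally, $\mm_{g,n}^{(r)}$ is locally defined by $r(r+1)/2$ equations. By Theorem \ref{van}, the complement of $X_r$ in it has codimension at least $m^2+m-r(r+1)/2\ge b+2$. Thus, it is a local complete intersection, and it is normal by Serre's criterion. Its constant sheaf is a shifted perverse sheaf, so that the restriction to $X_r$ is an isomorphism on $H^i$ for $i\le b$. The case $i=0$ shows that the stratum is non-empty and connected, hence irreducible.
\end{proof}

\section{Number of curves of large genus}\label{sec:3}
We count the rational points of a stack with the usual weights $1/|\op{Aut}|$. This gives the number of rational points of its coarse space, as in \cite{nr}. From the computations of Section \ref{sec:2} we obtain:

\begin{teor}\label{count}
Let $r,n\ge0$, $N\ge1$ and $g\ge48(r+2N+4)^8$. For every power $q$ of $p$,
$$
|\mm_{g,n}^{(r)}(\fq)|=\frac{q^{3g-3+n-r(r+1)/2}\,\bigl(1+O(q^{-N})\bigr)}{(1-q^{-1})^{n}\prod_{i=1}^r(1-q^{-i})\prod_{i=1}^\infty(1-q^{-2i})},
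$$
where the implied constant depends only on $g$, $n$ and $p$.
\end{teor}

\begin{proof}
The points outside $X_r$ are absorbed by the error term. The stack $X_r$ is smooth and defined over $\mathbb F_p$; let $d$ be its dimension. By the trace formula and Poincar\'e duality,
$$
|X_r(\fq)|=q^d\sum_i(-1)^i\op{Tr}\bigl(\op{Frob}_q^{-1},H^i(X_r)\bigr).
$$
By Deligne's bound on weights, the terms of the sum with $i\ge2N$ are $O(q^{-N})$. For $i<2N$ the groups are given by Theorem \ref{main}. They are spanned by algebraic classes defined over $\mathbb F_p$, so that $\op{Frob}_q$ acts on them as $q^{i/2}$. The formula is the Hilbert series of $\mathcal R_r$.
\end{proof}

The same computation with the ring $\mathcal R$ gives $|\mm_{g,n}(\fq)|$. Since $\prod_{i\ge1}(1-q^{1-2i})=\prod_{i\ge1}(1+q^{-i})^{-1}$, we get:

\begin{cor}
Let $g\ge48(r+2N+4)^8$. Up to a factor $1+O(q^{-N})$, the curves of genus $g$ over $\fq$ are distributed according to their $a$-number in the following proportions, the first row being the case $r=0$:
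\begin{center}
\renewcommand\arraystretch{1.6}
\begin{tabular}{|c|c|}\hline
ordinary&$\prod_{i=1}^\infty(1+q^{-i})^{-1}$\\ \hline
$a$-number $r$&$q^{-r(r+1)/2}\prod_{i=1}^\infty(1+q^{-i})^{-1}\prod_{i=1}^r(1-q^{-i})^{-1}$\\ \hline
\end{tabular}
\end{center}
\end{cor}

The quotient $|\mm_{g,n}^{(r)}(\fq)|/|\mm_g^{(r)}(\fq)|$ is the $n$-th factorial moment of the number of rational points of a curve with $a$-number $r$. By Theorem \ref{count} it equals $\bigl(q+1+1/(q-1)\bigr)^n$, up to the same factor. These are the moments of the Poisson law proposed in \cite{ae} for the family of all curves. Thus, to this precision, they do not change when the $a$-number is prescribed.

\end{document}
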